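\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,lmodern}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\VV}{\mathcal V}
\newcommand{\Vc}{\mathcal V_{\mathrm{cub}}}
\newcommand{\Vp}{\mathcal V_{\mathrm{proj}}}
\newcommand{\Va}{\mathcal V_{\mathrm{Abel}}^{\,n}}
\newcommand{\BB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Center conditions of cubic vector fields]{Center conditions and cyclicity of cubic vector fields on the plane}
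\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an effective solution of the center problem for planar cubic vector fields. From an infinitesimal unfolding of the vector field, we construct a derivation of the ring of coefficients which sends each focal value to a non-zero multiple of the next one, modulo those before it. It follows that the chain of Bautin ideals stops at its first repetition, so that the Bautin ideal is computable. We also obtain explicit upper bounds for the order of a weak focus and for the number of small limit cycles. The same results hold for foliations of degree three on the projective plane and for systems of Abel type of any degree.
\end{abstract}

\keywords{center problem, focal value, Bautin ideal, cyclicity, unfolding}

\maketitle

\section*{Introduction and Preliminaries}

Let $X=P\dx+Q\dy$ be a polynomial vector field which vanishes at the origin and has the linear part $X_1=y\dx-x\dy$. Put $r=(x^2+y^2)/2$ and denote by $R=x\dx+y\dy$ the radial vector field. There is always a formal series $H=r+\cdots$ such that
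\begin{equation}\label{eqfocal}
X(H)=\sum_{k\geq1}V_k\,r^{k+1}.
\end{equation}
The numbers $V_k$ are the \emph{focal values} of $X$. The origin is a \emph{center} if all of them vanish, and a \emph{weak focus of order $k$} if $V_k$ is the first one that does not. By the theorem of Poincar\'e and Lyapunov, a real field has a center exactly when all its orbits near the origin are closed.

When $X$ runs over a linear family, the $V_k$ are polynomials in the coefficients of $X$. We write $\BB_k=(V_1,\ldots,V_k)$. The union $\BB$ of these ideals is the \emph{Bautin ideal}, its zero set is the \emph{center variety}, and the least $\nu$ such that $\BB=\BB_\nu$ is the \emph{Bautin index}. The \emph{cyclicity} of the family is the largest number of limit cycles which bifurcate from the origin when a real field $X$ as above is perturbed inside the family. Hilbert's basis theorem shows that $\nu$ is finite, but it gives neither a bound nor a rule for stopping the computation. The effective \emph{center problem} asks how many focal values have to be computed in a given degree \cite{IY,RS}.

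Quadratic centers were classified by Dulac \cite{Dul}, and Bautin \cite{Bau} proved that $\nu=3$ for quadratic fields. Cubic fields without quadratic terms were treated by Sibirskii \cite{Sib}, and the centers of Li\'enard systems are described in \cite{Chr}. For general cubic fields, there are long lists of centers \cite{Zol1} and experimental counts of components over finite fields \cite{Bot}. The cyclicity was shown to be at least $11$ in \cite{Zol2} and at least $12$ in \cite{GGT}. The estimates of \cite{PP} concern the number of algebraically independent focal values, which bounds neither $\nu$ nor the order of a focus. As far as we know, no explicit upper bound for the order, the Bautin index or the cyclicity, and no stopping rule, was available for cubic fields.

We consider the following spaces of vector fields $P\dx+Q\dy$:
\begin{itemize}
\item $\Vc$, the \emph{cubic} fields, for which $\deg P,\deg Q\leq3$;
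\item $\Vp$, the sums of a cubic field and of $s_3R$ with $s_3$ a cubic form, which define the foliations of degree three on the projective plane;
\item $\Va$, $n\geq3$, the fields \emph{of Abel type}, for which $\deg P,\deg Q\leq n$, $\deg_yP\leq1$ and $\deg_yQ\leq3$.
\end{itemize}
The last ones include the Li\'enard and Kukles systems. In each of these spaces, the general element with linear part $X_1$ is
\begin{equation}\label{eqX}
X=X_1+a_1E_1+\cdots+a_mE_m,
\end{equation}
where the $E_i$ are linearly independent homogeneous fields of degree at least $2$ with rational coefficients, and $m=14$, $18$, $6n-7$ respectively. We put $\Lambda=\Q[a_1,\ldots,a_m]$.

\begin{thmA}
For each of the families $\Vc$, $\Vp$, $\Va$ there is an explicit derivation $D$ of $\Lambda$, with coefficients of degree at most $3$, such that
\[
DV_k\equiv(k+2)V_{k+1}\pmod{\BB_k}\qquad\text{for all }k\geq1.
\]
Moreover:
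\begin{itemize}
\item[(i)] $\BB_k=(V_1,DV_1,\ldots,D^{k-1}V_1)$, and $\nu$ is the first integer $k$ such that $V_{k+1}\in\BB_k$. In particular, $\BB$ is computable.
\item[(ii)] The origin is a center as soon as the first $2^{2m-1}m(3m-3)^{2m}$ focal values vanish.
\item[(iii)] The Bautin index and the cyclicity are less than $4^{(m2^{m-2}+2)^m}$.
\end{itemize}
For cubic fields, the number in \textup{(ii)} is less than $10^{54}$ and the number in \textup{(iii)} is less than $2^{2^{225}}$.
\end{thmA}

In the work of Truong \cite{Tru} on normal forms of quasi-homogeneous foliations, a $1$-form is split into a hamiltonian and a radial term by contraction with $R$, and the free coefficients of the hamiltonian term are matched with Mattei's moduli of unfoldings \cite{Mat}. We use a division by the coordinates, which we write in terms of this splitting, to produce an infinitesimal unfolding of a cubic field which is again cubic and which pushes the singular point across the leaves. Its effect on the right hand side of \eqref{eqfocal} is essentially a differentiation with respect to $r$. The bounds then follow from a theorem of Gabrielov \cite{Gab} and an argument of Novikov and Yakovenko \cite{NY}. We do not expect them to be close to the true values, and we do not list the components of the center variety.

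\section{Focal values of the general vector field}

From now on, $\VV$ is one of the three families and $X$ is the field \eqref{eqX}. All series, forms and vector fields have coefficients in $\Lambda$.

\begin{notation}
The symbol $O(j)$ stands for a series in $(x,y)$ of order at least $j$, and $f_j$ is the homogeneous component of degree $j$ of $f$. A congruence between series modulo an ideal of $\Lambda$ is meant coefficient by coefficient. We put $\BB_0=(0)$.
\end{notation}

The products $(x+iy)^p(x-iy)^q$ are eigenvectors of $X_1$, with eigenvalue zero only if $p=q$. Hence the space of forms of degree $j$ over $\Q$ is the direct sum of the image $N_j$ of $X_1$, on which $X_1$ is bijective, and of its kernel. The kernel is spanned by $r^{j/2}$ for even $j$ and is zero for odd $j$. This decomposition remains valid over every $\Q$-algebra.

It follows that \eqref{eqfocal} can be solved degree by degree, in a unique way if we require $H_j\in N_j$ for $j\geq3$. This fixes $H$ and the polynomials $V_k\in\Lambda$. Give to $a_i$ the weight $w_i=\deg E_i-1\geq1$. By induction, the coefficients of $H_j$ are quasi-homogeneous of weight $j-2$ and $V_k$ is quasi-homogeneous of weight $2k$. In particular, $\deg V_1\leq2$.

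\begin{lemma}\label{lemobs}
Let $k\geq0$ and $c\in\Lambda$. If there is a series $f$ such that
\[
X(f)\equiv c\,r^{k+1}+O(2k+3)\pmod{\BB_k},
\]
then $c\in\BB_k$.
\end{lemma}

\begin{proof}
We work over $\Lambda/\BB_k$, where $X(H)=O(2k+4)$. The hypothesis is preserved if we subtract from $f$ a power series in $H$. Since $H^j=r^j+O(2j+1)$, we can therefore assume that $f_j\in N_j$ for all $j$. Suppose that $f\neq0$ and let $f_j$ be its first non-zero component. The first non-zero component of $X(f)$ is $X_1(f_j)$. It lies in $N_j$, so it is not a constant multiple of $r^{k+1}$. This forces $j\geq2k+3$. Thus $X(f)=O(2k+3)$ in all cases, and $c=0$.
\end{proof}

\section{Infinitesimal unfoldings}

Denote by $\omega=Pdy-Qdx$ the $1$-form dual to $X$. For two vector fields we write $Z\wedge Z'=(dx\wedge dy)(Z,Z')$, so that $\omega(Z)=X\wedge Z$. The Leibniz rule for the Lie derivative gives
\begin{equation}\label{eqLeib}
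X(Z\wedge Z')=(Z\wedge Z')\Div X+[X,Z]\wedge Z'+Z\wedge[X,Z'].
\end{equation}

\begin{notation}
An \emph{infinitesimal unfolding} of $X$ is a pair $(u,Y)$, formed by a polynomial and a polynomial vector field, such that
\begin{equation}\label{equnf}
X\wedge Y=u\Div X-X(u).
\end{equation}
\end{notation}

This is the classical notion of \cite{Suw,GM}. If $\eta$ is the form dual to $Y$, then \eqref{equnf} is the integrability condition for $\omega+t\eta+u\,dt$ along $t=0$. The infinitesimal unfoldings form a $\Lambda$-module. By \eqref{eqLeib}, it contains the \emph{trivial} pairs
\begin{equation}\label{eqtriv}
\bigl(X\wedge Z,\ [Z,X]+cX\bigr),
\end{equation}
where $Z$ is a polynomial vector field and $c\in\Lambda$. A trivial pair satisfies $u(0)=0$. The next lemma describes how a pair with $u(0)=1$ acts on $H$.

\begin{lemma}\label{lemvar}
Let $(u,Y)$ be an infinitesimal unfolding with $u(0)=1$. There is a series $f$ such that, for every $k\geq0$,
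\[
Y(H)\equiv X(f)+(k+2)V_{k+1}r^{k+1}+O(2k+3)\pmod{\BB_k}.
\]
\end{lemma}

\begin{proof}
The form $\xi_0=\frac12(ydx-xdy)$ satisfies $\xi_0(X)=r+O(3)$. Since $P=y+O(2)$ and $Q=-x+O(2)$, we have $\Lambda[[x,y]]=\Lambda[[P,Q]]$. Hence there is a formal $1$-form $\xi$ such that $\xi(X)=r$ and the coefficients of $\xi-\xi_0$ are $O(2)$.

Put $g=\sum_{j\geq1}V_jr^j$. By \eqref{eqfocal}, the form $dH-g\xi$ vanishes on $X$. As $P,Q$ is a regular sequence, there is a series $\mu$ such that
\[
dH=\mu\omega+g\xi.
\]
Taking the exterior derivative, we get
\begin{equation}\label{eqdiv}
\Div(\mu X)\,dx\wedge dy=-d(g\xi).
\end{equation}
Evaluating $dH$ on $Y$ and using \eqref{equnf}, we get
\begin{align*}
Y(H)&=\mu\bigl(u\Div X-X(u)\bigr)+g\,\xi(Y)\\
&=-X(\mu u)+u\Div(\mu X)+g\,\xi(Y).
\end{align*}
Modulo $\BB_k$ we have $g=V_{k+1}r^{k+1}+O(2k+4)$, so $g\,\xi(Y)=O(2k+3)$. Moreover,
\[
d(r^{k+1}\xi_0)=-(k+2)r^{k+1}dx\wedge dy.
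\]
By \eqref{eqdiv}, $\Div(\mu X)\equiv(k+2)V_{k+1}r^{k+1}+O(2k+3)$. Since $u(0)=1$, the lemma holds with $f=-\mu u$.
\end{proof}

\section{Decomposition of cubic vector fields}

We now look for an infinitesimal unfolding with $u(0)=1$ which does not leave the family. It will come from a division of $X$ by the coordinates.

\begin{lemma}\label{lembracket}
Let $Z_1,Z_2$ be polynomial vector fields and $\alpha,\beta$ polynomials such that
\begin{equation}\label{eqsplit}
X=xZ_1+yZ_2,\qquad Z_1(x)+Z_2(y)=x\alpha+y\beta.
\end{equation}
Then
\begin{equation}\label{eqY}
u=Z_1\wedge Z_2,\qquad Y=\alpha Z_2-\beta Z_1-[Z_1,Z_2]
\end{equation}
is an infinitesimal unfolding, and $u(0)=1$.
\end{lemma}

\begin{proof}
Put $W=[Z_1,Z_2]$. We have
\begin{align*}
[X,Z_1]&=-Z_1(x)Z_1-Z_1(y)Z_2-yW,\\
[X,Z_2]&=-Z_2(x)Z_1-Z_2(y)Z_2+xW.
\end{align*}
Substituting in \eqref{eqLeib}, we obtain
\[
u\Div X-X(u)=(x\alpha+y\beta)u-X\wedge W.
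\]
This is \eqref{equnf}, because $xu=X\wedge Z_2$ and $yu=-X\wedge Z_1$. Finally, the values of $Z_1$ and $Z_2$ at the origin are $-\dy$ and $\dx$, so $u(0)=1$.
\end{proof}

The following decomposition is the homogeneous case of the one in \cite[Section 5]{Tru}. It is also known as the conservative-dissipative splitting, see \cite{AGG}.

\begin{lemma}\label{lemdec}
If $\VV=\Vc$ or $\VV=\Vp$, there are polynomials $h=r+O(3)$ and $s=O(1)$ such that
\[
\omega=dh+s(xdy-ydx),\quad\text{that is,}\quad X=(\dy h)\dx-(\dx h)\dy+sR.
\]
We have $\deg h\leq4$ in both cases, $\deg s\leq2$ for $\Vc$ and $\deg s\leq3$ for $\Vp$.
\end{lemma}

\begin{proof}
The polynomial $q=\omega(R)=X\wedge R$ has degree at most $4$, since the quartic part of $X$ is a multiple of $R$. Put $h=\sum_{j\geq2}q_j/j$. By Euler's identity, $\omega-dh$ vanishes on $R$, so it is a polynomial multiple of $xdy-ydx$. The other assertions follow by comparing the terms of lowest and highest degree.
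\end{proof}

\begin{lemma}\label{lemclosed}
For each of the three families there is a solution of \eqref{eqsplit}, with coefficients of degree at most $1$ in $a=(a_1,\ldots,a_m)$, such that the field $Y$ of \eqref{eqY} belongs to $\Lambda\otimes\VV$.
\end{lemma}

\begin{proof}
For the first two families, take $h$ and $s$ from Lemma \ref{lemdec}. Writing $\partial_1=\dx$ and $\partial_2=\dy$, put
\[
h^{ij}=\sum_{d\geq2}\frac{\partial_i\partial_jh_d}{d-1},\qquad
\alpha=\sum_{d\geq1}\frac{\dx s_d}{d},\qquad
\beta=\sum_{d\geq1}\frac{\dy s_d}{d},
\]
\[
Z_1=h^{12}\dx-h^{11}\dy+\alpha R,\qquad Z_2=h^{22}\dx-h^{12}\dy+\beta R.
\]
Euler's identity gives $\partial_ih=xh^{i1}+yh^{i2}$ and $s=x\alpha+y\beta$. Hence $X=xZ_1+yZ_2$. The hamiltonian terms cancel in $Z_1(x)+Z_2(y)$, which is therefore equal to $x\alpha+y\beta$.

\underline{Case $\VV=\Vc$}. The fields $Z_1,Z_2$ have degree at most $2$, and $\alpha,\beta$ have degree at most $1$. So $Y$ has degree at most $3$.

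\underline{Case $\VV=\Vp$}. The cubic parts of $Z_1$ and $Z_2$ are $\alpha_2R$ and $\beta_2R$. These two fields commute, so $Y$ has no term of degree $5$. Let $W_i$ be the quadratic part of $Z_i$. Modulo multiples of $R$, the part of degree $4$ of $Y$ is
\[
\alpha_2W_2-\beta_2W_1-[\alpha_2R,W_2]-[W_1,\beta_2R].
\]
This is a multiple of $R$, because $[\varphi R,W_i]=\varphi W_i-W_i(\varphi)R$ for every function $\varphi$.

\underline{Case $\VV=\Va$}. Here we divide first by $x$ and then by $y$. Put
\[
Z_2=\frac{X|_{x=0}}{y},\qquad Z_1=\frac{X-yZ_2}{x},\qquad T=Z_1(x)+Z_2(y).
\]
Since $T(0)=0$, we can define $\beta=T(0,y)/y$ and $\alpha=(T-y\beta)/x$, and \eqref{eqsplit} holds. Up to terms of lower degree in $y$, we have
\begin{gather*}
Z_1=(Fy+\cdots)\dx+(Gy^3+\cdots)\dy,\\
Z_2=\dx+(ey^2+\cdots)\dy,\qquad \beta=ey+\cdots,
\end{gather*}
with $F,G\in\Lambda[x]$ and $e\in\Lambda$. The total degrees of $Z_1,Z_2,\alpha,\beta$ are at most $n-1$, $2$, $n-2$, $1$. Hence $\deg Y\leq n$. As $\deg_y\alpha\leq1$, the field $\alpha Z_2$ is of Abel type. The only terms of $\beta Z_1$ which are not of Abel type are
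\[
eFy^2\dx+eGy^4\dy,
\]
and those of $[Z_1,Z_2]$ are
\[
-eFy^2\dx+(2-3)eGy^4\dy.
\]
They cancel in $Y$.
\end{proof}

\section{The derivation of the ring of coefficients}

The field $Y$ is not yet tangent to the affine space \eqref{eqX}, since it has a constant part and a linear part. We remove them, except for the trace, by means of trivial pairs.

\begin{lemma}\label{lemnorm}
There are polynomials $d_1,\ldots,d_m\in\Lambda$ of degree at most $3$ and an infinitesimal unfolding $(\bar u,\bar Y)$ such that $\bar u(0)=1$ and
\[
\bar Y=V_1R+d_1E_1+\cdots+d_mE_m.
\]
\end{lemma}

\begin{proof}
Each of the three families contains the affine vector fields and is stable under the brackets with $\dx$, $\dy$, $x\dy$ and $y\dy$. Let $(u,Y)$ be the pair given by Lemmas \ref{lembracket} and \ref{lemclosed}. The coefficients of $Y$ have degree at most $2$ in $a$. Write $Y(0)=e_1\dx+e_2\dy$. Since $Z_1(0)$ and $Z_2(0)$ do not depend on $a$, the polynomials $e_1,e_2$ have degree at most $1$. The field
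\[
Y'=Y+[e_2\dx-e_1\dy,X]
\]
vanishes at the origin, and its coefficients have degree at most $2$ in $a$. Write its linear part as
\[
\kappa R+c_0X_1+c_1(x\dx-y\dy)+c_2(y\dx+x\dy).
\]
We have $[x\dy,X_1]=x\dx-y\dy$ and $[y\dy,X_1]=y\dx+x\dy$. Therefore
\[
\bar Y=Y'-c_0X-[(c_1x+c_2y)\dy,X]
\]
is an element of $\Lambda\otimes\VV$ of the form $\kappa R+\sum d_iE_i$, with $\deg d_i\leq3$. By \eqref{eqtriv}, it is the second member of an infinitesimal unfolding $(\bar u,\bar Y)$ with $\bar u(0)=1$.

It remains to compute $\kappa$. We have $\bar Y(H)=2\kappa r+O(3)$. Lemma \ref{lemvar} with $k=0$ gives $X(f)=2(\kappa-V_1)r+O(3)$. By Lemma \ref{lemobs}, $\kappa=V_1$.
\end{proof}

\begin{notation}
We put $D=\sum_{i=1}^md_i\frac{\partial}{\partial a_i}$, and we let $D$ act on series and on vector fields through their coefficients. Thus $DX=\bar Y-V_1R$.
\end{notation}

\begin{lemma}\label{lemrec}
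For every $k\geq1$ we have $DV_k\equiv(k+2)V_{k+1}\pmod{\BB_k}$. In particular, $D\BB_k\subset\BB_{k+1}$.
\end{lemma}

\begin{proof}
We use induction on $k$. Applying $D$ to \eqref{eqfocal}, we obtain
\[
\bar Y(H)-V_1R(H)+X(DH)=\sum_{j\geq1}(DV_j)\,r^{j+1}.
\]
Now reduce this identity modulo $\BB_k$. The term $V_1R(H)$ disappears. For $j<k$, the induction hypothesis gives $DV_j\in\BB_{j+1}\subset\BB_k$. Replacing $\bar Y(H)$ by its expression from Lemma \ref{lemvar}, we get
\[
X(f+DH)\equiv\bigl(DV_k-(k+2)V_{k+1}\bigr)r^{k+1}+O(2k+3)\pmod{\BB_k}.
\]
We conclude by Lemma \ref{lemobs}.
\end{proof}

\section{The length of the chain of Bautin ideals}

We first bound the order of a focus, using the following theorem of Gabrielov \cite{Gab}. \emph{Let $\zeta$ be a vector field on $\C^m$ with polynomial coefficients of degree at most $q\geq1$, let $\zeta(a)\neq0$, and let $F$ be a polynomial of degree at most $p$, where $p\geq m-1$. If $F$ does not vanish identically on the trajectory of $\zeta$ through $a$, then its restriction to this trajectory vanishes at $a$ with multiplicity at most}
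\[
2^{2m-1}\sum_{i=1}^m\bigl(p+(i-1)(q-1)\bigr)^{2m}.
\]

\begin{lemma}\label{lemorder}
The order of a weak focus in $\VV$, with real or complex coefficients, is at most $2^{2m-1}m(3m-3)^{2m}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemrec} and induction,
\begin{equation}\label{eqiter}
D^jV_1\equiv\tfrac12(j+2)!\;V_{j+1}\pmod{\BB_j}\qquad\text{for all }j\geq0.
\end{equation}
Let $a\in\C^m$ define a weak focus of order $k+1\geq2$. By \eqref{eqiter}, $D^jV_1(a)=0$ for $j<k$ and $D^kV_1(a)\neq0$. So the vector field $D$ does not vanish at $a$, and $V_1$ has a zero of multiplicity exactly $k$ on its trajectory through $a$. Gabrielov's theorem with $p=m-1$ and $q=3$ gives
\[
k\leq2^{2m-1}\sum_{i=1}^m(m+2i-3)^{2m}<2^{2m-1}m(3m-3)^{2m}.\qedhere
\]
\end{proof}

The cyclicity depends on the ideals $\BB_k$ and not only on their zero sets. We follow the argument of \cite{NY} for chains generated by a derivation, and we keep track of the constants. We need the following consequence of the bounds for the arithmetic degree and for the regularity in \cite[Proposition 3.6 and Theorem 3.7]{BM}. \emph{Let $I$ be a homogeneous ideal of $S=\C[b_1,\ldots,b_m]$ generated in degrees at most $e$, and let $\fp$ be a homogeneous prime ideal. Then every submodule of finite length of $(S/I)_\fp$ has length at most}
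\begin{equation}\label{eqBM}
\operatorname{reg}(I)^m\leq(2e)^{m2^{m-2}}.
\end{equation}

\begin{lemma}\label{lemindex}
There is an integer $k<4^{(m2^{m-2}+2)^m}$ such that $V_{k+1}\in\BB_k$.
\end{lemma}

\begin{proof}
For $k\geq1$, put $\fa_k=\{c\in\Lambda:cV_{k+1}\in\BB_k\}$, so that $\BB_{k+1}/\BB_k\simeq\Lambda/\fa_k$. If $c\in\fa_k$, then
\[
c\,DV_{k+1}=D(cV_{k+1})-V_{k+1}Dc\in\BB_{k+1}.
\]
By Lemma \ref{lemrec}, $cV_{k+2}\in\BB_{k+1}$. Hence $\fa_k\subset\fa_{k+1}$.

Embed $\Lambda$ in $S$ by $a_i=b_i^{w_i}$. Then $S$ is a free $\Lambda$-module, so
\[
\BB_{k+1}S/\BB_kS\simeq S/\fa_kS.
\]
All these ideals are homogeneous, and $\BB_kS$ is generated in degrees at most $2k$. Let $\delta_k$ be the Krull dimension of $S/\fa_kS$, with $\delta_k=-1$ if this ring is zero. The sequence $(\delta_k)$ is non-increasing, and $\delta_k=-1$ if and only if $V_{k+1}\in\BB_k$. The polynomial $V_1$ is not zero, as the field $X_1+y^3\dy$ shows. Since $V_1\in\fa_1$, we have $\delta_1\leq m-1$.

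Put $M=m2^{m-2}$ and $k'=k+(4k)^M$. We claim that $\delta_k\geq0$ implies $\delta_{k'}<\delta_k$. Otherwise, choose a minimal prime $\fp$ of $\fa_{k'}S$ of dimension $\delta_k$. It is homogeneous, and it is a minimal prime of $\fa_jS$ for every $j$ with $k\leq j\leq k'$. For these $j$, the module $(\BB_{j+1}S/\BB_jS)_\fp$ is non-zero and of finite length. So $(\BB_{k'+1}S/\BB_kS)_\fp$ is a submodule of $(S/\BB_kS)_\fp$ whose length is finite and greater than $(4k)^M$. This contradicts \eqref{eqBM} and proves the claim.

Starting from $k=1$ and replacing $k$ by $k'$ at most $m$ times, we reach an integer $k$ with $\delta_k=-1$. At each step, $4k'\leq(4k)^{M+2}$. Hence the last integer satisfies $4k\leq4^{(M+2)^m}$.
\end{proof}

\section{Center conditions and cyclicity of cubic vector fields}

\begin{thmA}
For each of the families $\Vc$, $\Vp$, $\Va$, the derivation $D$ has coefficients of degree at most $3$ and satisfies $DV_k\equiv(k+2)V_{k+1}\pmod{\BB_k}$ for all $k\geq1$. Moreover:
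\begin{itemize}
\item[(i)] $\BB_k=(V_1,DV_1,\ldots,D^{k-1}V_1)$, and $\nu$ is the first integer $k$ such that $V_{k+1}\in\BB_k$. In particular, $\BB$ is computable.
\item[(ii)] The origin is a center as soon as the first $2^{2m-1}m(3m-3)^{2m}$ focal values vanish.
\item[(iii)] The Bautin index and the cyclicity are less than $4^{(m2^{m-2}+2)^m}$.
\end{itemize}
For cubic fields, the number in \textup{(ii)} is less than $10^{54}$ and the number in \textup{(iii)} is less than $2^{2^{225}}$.
\end{thmA}

\begin{proof}
The first assertion is contained in Lemmas \ref{lemnorm} and \ref{lemrec}. The description of $\BB_k$ follows from \eqref{eqiter}. If $V_{k+1}\in\BB_k$, then $D\BB_k\subset\BB_{k+1}=\BB_k$. So $\BB_k$ contains every $D^jV_1$, and $\BB=\BB_k$. Membership in an ideal of $\Lambda$ is decided by a Gr\"obner basis, so we obtain $\BB$ by computing focal values until one of them lies in the ideal of the previous ones. This proves (i). Assertion (ii) is Lemma \ref{lemorder}. The bound for $\nu$ follows from (i) and Lemma \ref{lemindex}.

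For the cyclicity, denote by $X_a$ the field \eqref{eqX} at the point $a$, and fix $a^0\in\R^m$. A real field of $\VV$ close to $X_{a^0}$ has a singular point close to the origin, which we translate to the origin. Its linear part is then the sum of a multiple of $R$ and of a traceless field $L$ close to $X_1$. After a constant change of time, we have $\det L=1$. In the coordinates $(x,L(x))$, the field $L$ becomes $X_1$. These operations preserve $\VV$, so it is enough to consider the fields $X_a+\tau R$ with $(a,\tau)$ close to $(a^0,0)$. Bautin's theorem (\cite{Bau}, see also \cite[Chapter 6]{RS}) states that if $\BB=\BB_\nu$, then these fields have at most $\nu$ limit cycles in a fixed small neighborhood of the origin. This proves (iii).

Finally, let $m=14$. We have $2^{27}\cdot14\cdot39^{28}<10^{54}$. Moreover, $14\cdot2^{12}+2<2^{16}$, so the number in (iii) is less than $4^{2^{224}}=2^{2^{225}}$.
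\end{proof}

The derivation also allows one to prove that given conditions are sufficient for a center, without finding a first integral or a symmetry.

\begin{corollary}\label{corsuff}
Let $\Sigma\subset\C^m$ be an algebraic set.
\begin{itemize}
\item[(i)] If $V_1$ vanishes on $\Sigma$ and $D$ preserves the ideal of $\Sigma$, then $\Sigma$ consists of centers. The center variety is the largest set with these two properties.
\item[(ii)] Suppose that $\Sigma$ is an irreducible component of the zero set of $\BB_k$, that $\BB_k$ is reduced at the generic point of $\Sigma$, and that $V_{k+1}$ vanishes on $\Sigma$. Then $\Sigma$ is an irreducible component of the center variety.
\end{itemize}
\end{corollary}

\begin{proof}
In (i), the ideal of $\Sigma$ contains every $D^jV_1$, hence it contains $\BB$. Conversely, $D$ preserves $\BB$, and therefore its radical, since the characteristic is zero.

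In (ii), localize $\C[a]$ at the prime ideal of $\Sigma$. There both $\BB_k$ and $\BB_{k+1}$ generate the maximal ideal. By Lemma \ref{lemrec}, this ideal is preserved by $D$, so it contains $\BB$. Thus $\Sigma$ lies in the center variety, which in turn lies in the zero set of $\BB_k$.
\end{proof}

\begin{remark}
For a general field of degree $n$, Lemmas \ref{lemvar} and \ref{lembracket} remain true, but the field $Y$ has degree $2n-3$. The method applies to cubic fields because $2n-3\leq n$ for $n\leq3$. It gives no bound for the full family of fields of degree $n\geq4$.
\end{remark}

\begin{example}
Quadratic fields provide a comparison with classical formulas. These are shorter in complex coordinates, where $r=xy$ and
\[
X=(x+Ax^2+Bxy+Cy^2)\dx-(y+A'y^2+B'xy+C'x^2)\dy.
\]
The construction is the same, except that the pair \eqref{eqY} is multiplied by $-1$ to get $u(0)=1$, and that $y\dx$ and $x\dy$ are used to normalize the linear part. Put
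\[
p=B(B-A')+3B'C,\qquad p'=B'(B'-A)+3BC'.
\]
The field $Y'$ is linear, with trace $2V_1=2(A'B'-AB)$ and off-diagonal part $-py\dx+p'x\dy$. Up to a polynomial multiple of the Euler derivation, which preserves every homogeneous ideal, we find
\begin{gather*}
2DA=p'B+pC',\qquad 2DB=p(2A+B')+2p'C,\\
2DC=p(A'+B),
\end{gather*}
together with the three formulas obtained by exchanging primed and unprimed letters. Modulo $V_1$, this gives
\[
3V_2\equiv DV_1\equiv(2A'-B)(A'+2B)BC'-(2A-B')(A+2B')B'C,
\]
which is the known second focal value. On the subspace $A+2B'=A'+2B=0$, we have $V_1=0$ and
\begin{align*}
2D(A+2B')&=15B'(CC'-BB'),\\
2D(A'+2B)&=15B(CC'-BB'),\\
2D(BB'-CC')&=18BB'(CC'-BB').
\end{align*}
By Corollary \ref{corsuff}, the quadric $BB'=CC'$ of this subspace consists of centers. It is the component of highest codimension in Dulac's list.
\end{example}

\begin{remark}
On the center variety, the infinitesimal unfolding integrates to a true one. Let $a(t)$ be the trajectory of $D$ through a center, and let $\omega_t$ and $\bar u_t$ be the values of $\omega$ and $\bar u$ at $a(t)$. Since $V_1(a(t))=0$, the derivative of $X_{a(t)}$ with respect to $t$ is $\bar Y$. By \eqref{equnf}, the form
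\[
\omega_t+\bar u_t\,dt
\]
is integrable. It does not vanish along $x=y=0$, because $\bar u_t(0)=1$. Thus every cubic center is a point of tangency of the plane $t=0$ with a codimension one foliation of $\C^2\times(\C,0)$ whose sections by the planes $t=\mathrm{const}$ are all cubic. If the trajectory is constant, then \eqref{equnf} shows that $\bar u$ is an inverse integrating factor of degree at most $4$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGG} A. Algaba, C. Garc\'ia, J. Gin\'e, \emph{Analytic integrability around a nilpotent singularity}, arXiv:1805.01726.

\bibitem{Bau} N. N. Bautin, \emph{On the number of limit cycles which appear with the variation of coefficients from an equilibrium position of focus or center type}, Mat. Sbornik \textbf{30(72)} (1952), 181--196.

\bibitem{BM} D. Bayer, D. Mumford, \emph{What can be computed in algebraic geometry?}, in: Computational algebraic geometry and commutative algebra (Cortona, 1991), Cambridge Univ. Press, 1993, 1--48.

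\bibitem{Bot} H.-C. Graf von Bothmer, \emph{Experimental results for the Poincar\'e center problem}, Nonlinear Differential Equations Appl. \textbf{14} (2007), 671--698.

\bibitem{Chr} C. Christopher, \emph{An algebraic approach to the classification of centers in polynomial Li\'enard systems}, J. Math. Anal. Appl. \textbf{229} (1999), 319--329.

\bibitem{Dul} H. Dulac, \emph{D\'etermination et int\'egration d'une certaine classe d'\'equations diff\'erentielles ayant pour point singulier un centre}, Bull. Sci. Math. \textbf{32} (1908), 230--252.

\bibitem{Gab} A. Gabrielov, \emph{Multiplicity of a zero of an analytic function on a trajectory of a vector field}, in: The Arnoldfest, Fields Inst. Commun. \textbf{24}, Amer. Math. Soc., 1999, 191--200.

\bibitem{GGT} J. Gin\'e, L. F. S. Gouveia, J. Torregrosa, \emph{Lower bounds for the local cyclicity for families of centers}, J. Differential Equations \textbf{275} (2021), 309--331.

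\bibitem{GM} X. G\'omez-Mont, \emph{Unfoldings of holomorphic foliations}, Publ. Mat. \textbf{33} (1989), 501--515.

\bibitem{IY} Yu. Ilyashenko, S. Yakovenko, \emph{Lectures on analytic differential equations}, Grad. Stud. Math. \textbf{86}, Amer. Math. Soc., 2008.

\bibitem{Mat} J.-F. Mattei, \emph{Modules de feuilletages holomorphes singuliers. I. \'Equisingularit\'e}, Invent. Math. \textbf{103} (1991), 297--325.

\bibitem{NY} D. Novikov, S. Yakovenko, \emph{Trajectories of polynomial vector fields and ascending chains of polynomial ideals}, Ann. Inst. Fourier \textbf{49} (1999), 563--609.

\bibitem{PP} M. N. Popa, V. V. Pricop, \emph{The center and focus problem: algebraic solutions and hypotheses}, CRC Press, 2021.

\bibitem{RS} V. G. Romanovski, D. S. Shafer, \emph{The center and cyclicity problems: a computational algebra approach}, Birkh\"auser, 2009.

\bibitem{Sib} K. S. Sibirskii, \emph{On the number of limit cycles in the neighborhood of a singular point}, Differ. Uravn. \textbf{1} (1965), 53--66.

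\bibitem{Suw} T. Suwa, \emph{A theorem of versality for unfoldings of complex analytic foliation singularities}, Invent. Math. \textbf{65} (1981), 29--48.

\bibitem{Tru} Truong Hong Minh, \emph{Normal forms of topologically quasi-homogeneous foliations on $(\C^2,0)$}, arXiv:1309.1411.

\bibitem{Zol1} H. \.Zo\l\k{a}dek, \emph{The classification of reversible cubic systems with center}, Topol. Methods Nonlinear Anal. \textbf{4} (1994), 79--136.

\bibitem{Zol2} H. \.Zo\l\k{a}dek, \emph{Eleven small limit cycles in a cubic vector field}, Nonlinearity \textbf{8} (1995), 843--860.

\end{thebibliography}

\end{document}
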